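\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eqdef}{\stackrel{\rm def}{=}}
\DeclareMathOperator{\dv}{div}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\title{Solitary waves of the two-layer Euler system:\\ absence of overturning and existence at every admissible speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study solitary waves at the interface between two layers of ideal fluid, bounded by a flat bottom and a rigid lid, without surface tension. The two-layer Green-Naghdi model predicts that such waves exist exactly for speeds between the long-wave speed and an explicit maximal speed, and that they broaden into a bore as the maximal speed is approached. We prove this for the full Euler system, with no smallness assumption, for all density and depth ratios at which the waves are of depression. This is the case of a thin upper layer, as in the ocean. The key step is that a solitary wave of depression cannot overhang, and that its interface is always inclined at less than $60^\circ$. This decides the alternative between overturning and broadening left by Amick and Turner in 1986. We obtain the same range of speeds for waves of elevation when the density contrast is small. Over an infinitely deep lower layer we obtain waves of every supercritical speed and of arbitrarily large amplitude.
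\end{abstract}

\section{Introduction}
\subsection{Motivation}
This paper concerns solitary waves traveling along the interface between two homogeneous layers of ideal fluid under gravity. In the ocean their amplitude is often several times the depth of the upper layer~\cite{HM}, which puts them beyond weakly nonlinear theories. They are commonly described by the two-layer Green-Naghdi model~\cite{Miyata,CC}, whose traveling waves solve an explicit ordinary differential equation. According to this model, solitary waves exist exactly when the speed lies between that of infinitesimal long waves and a maximal speed $c_{\max}$. Near $c_{\max}$ they develop a wide plateau, and each flank converges to a bore. The model is derived for long waves, but it compares well with computations and experiments up to large amplitudes~\cite{CCMRS}. Duch\^ene, Israwi and Talhouk~\cite{DIT} modified it so as to reproduce the exact dispersion relation, and raised the question of traveling waves once explicit formulas are lost. Small solitary waves of their systems were constructed in~\cite{DNW}. Here we ask whether the Green-Naghdi prediction is true, at all amplitudes, for the full Euler system which all these models approximate.

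The closest earlier result is due to Amick and Turner~\cite{AT86}. They constructed an unbounded connected set of solitary waves of the full Euler system, and showed that along this set either the waves broaden into a bore or the interface overturns. Both broadening~\cite{TVB} and overturning~\cite{PG} are seen in computations, depending on the parameters. To the best of our knowledge the alternative has been decided only near the critical depth ratio, where the whole family has small amplitude~\cite{AT89,Mielke}. Elsewhere it was not known which speeds are attained. For bores, Chen, Walsh and Wheeler~\cite{CWW20,CWW25} constructed global families and proved that the family of elevation overturns; for the family of depression, overturning remains one of two alternatives in their theorem. When one layer is infinitely deep, the existence results of Amick~\cite{Amick94} and Sun~\cite{Sun} concern small waves, while the computations of Pullin and Grimshaw~\cite{PG} suggest that the amplitude is unlimited in the Boussinesq approximation.

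We show that solitary waves of depression never overturn, and deduce that the Green-Naghdi range of speeds and the broadening are exact.

\subsection{The full Euler system}\label{S.fE}
We use the dimensionless variables of~\cite{DIT}, with the amplitude and shallowness parameters set to one. The subscripts $1$ and $2$ refer to the upper and lower layer, $\gamma=\rho_1/\rho_2$ is the density ratio and $\delta=d_1/d_2$ is the depth ratio. The channel is $-\delta^{-1}<z<1$, the interface at rest is $z=0$, and infinitesimal long waves have speed $1$. We allow $0<\gamma\le1$, the value $\gamma=1$ being the Boussinesq approximation.

In the frame of a wave of speed $c>0$, write the velocity as $c(-\Psi_z,\Psi_x)$. Let $\Gamma$ be the interface and $\Psi_i$ the restriction of $\Psi$ to the layer $\Omega_i$. The irrotational Euler equations become
\begin{equation}\label{fE}
\left\{\begin{array}{ll}
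\Delta\Psi=0&\text{in }\Omega_1\cup\Omega_2,\\
\Psi=z&\text{on }\{z=1\}\cup\{z=-\delta^{-1}\},\\
\Psi=0&\text{on }\Gamma,\\
|\nabla\Psi_2|^2-\gamma|\nabla\Psi_1|^2=1-\gamma-2c^{-2}(\gamma+\delta)z\quad&\text{on }\Gamma.
\end{array}\right.
\end{equation}

\begin{Definition}
A {\em solitary wave} is a solution of~\eqref{fE} with the following properties. The interface $\Gamma\neq\{z=0\}$ is a smooth simple curve in the open channel, running from $x=-\infty$ to $x=+\infty$. Each $\Psi_i$ is smooth on $\overline{\Omega_i}$ with bounded derivatives, and $\nabla\Psi\to(0,1)$ uniformly as $|x|\to\infty$.

The wave is {\em of depression} if $\Gamma\subset\{z\le0\}$, and {\em of elevation} if $\Gamma\subset\{z\ge0\}$. It is {\em monotone} if $\Gamma$ is the graph of a smooth even function $\zeta$ with $|\zeta|$ nonincreasing on $(0,\infty)$.
\end{Definition}

For comparison, the solitary waves of the Green-Naghdi model satisfy, with $h_1=1-\zeta$ and $h_2=\delta^{-1}+\zeta$,
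\begin{equation}\label{GN}
\frac13\Big(\frac{\gamma}{h_1}+\frac{\delta^{-2}}{h_2}\Big)(\zeta')^2=\zeta^2\Big(\frac\gamma{h_1}+\frac1{h_2}-\frac{\gamma+\delta}{c^2}\Big).
\end{equation}
They exist for $1<c<c_{\max}$, and $\zeta(0)\to\zeta_*$ as $c\to c_{\max}$, where
\[
c_{\max}^2\eqdef1+\frac{(\delta-\sqrt\gamma)^2}{\delta(1+\sqrt\gamma)^2},\qquad \zeta_*\eqdef\frac{\delta-\sqrt\gamma}{\delta(1+\sqrt\gamma)}.
\]
They are of depression if $\delta<\sqrt\gamma$, and of elevation if $\delta>\sqrt\gamma$.

\subsection{Main results}
\begin{Theorem}[Range of speeds]\label{T.exist}
Let $0<\gamma\le1$ and $0<\delta<\sqrt\gamma$. The system~\eqref{fE} has a monotone solitary wave of depression with speed $c$ if and only if $1<c<c_{\max}$.
\end{Theorem}

\begin{Theorem}[No overturning]\label{T.slope}
Let $0<\gamma\le1$ and $\delta,c>0$. For every solitary wave of depression, $\inf\Psi_z>0$ and $\Gamma$ is the graph of a function $\zeta$ with
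\[\sup_\RR|\zeta'|<\sqrt3.\]
\end{Theorem}

In particular, the overturning alternative of~\cite{AT86} never occurs for waves of depression.

\begin{Theorem}[Broadening]\label{T.ends}
Let $\gamma,\delta$ be as in Theorem~\ref{T.exist}, and let $\zeta_n$ be any monotone solitary waves of depression, with speeds $c_n$. If $c_n\to1$, then $\zeta_n\to0$ uniformly. If $c_n\to c_{\max}$, then $\zeta_n\to\zeta_*$ locally uniformly. In the latter case there are $x_n\to\infty$ such that the waves centered at $x_n$ converge locally smoothly, along a subsequence, to a bore: a solution of~\eqref{fE} with $c=c_{\max}$ whose interface joins the level $\zeta_*$ monotonically to the level $0$.
\end{Theorem}

\begin{Theorem}[Waves of elevation]\label{T.elev}
For every $\bar\delta>1$ there is $\gamma_0<1$ with the following property. Let $\gamma_0\le\gamma\le1$ and $\sqrt\gamma<\delta\le\bar\delta$. A monotone solitary wave of elevation with speed $c$ and $\sup|\zeta'|<\sqrt3$ exists if and only if $1<c<c_{\max}$. The conclusions of Theorem~\ref{T.ends} hold for such waves.
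\end{Theorem}

When $\delta=0$, the condition at the bottom is replaced by the boundedness of $\Psi-z$.

\begin{Theorem}[Infinite depth]\label{T.deep}
Let $0<\gamma\le1$ and $\delta=0$. For every $c>1$ there is a monotone solitary wave of depression with speed $c$. It satisfies $|\zeta'|\le\sqrt3$ and $c^2-1\le|\zeta(0)|\le Cc^2/\gamma$, where $C$ is an absolute constant.
\end{Theorem}

\begin{Remark}[Scope]
The overturning found in~\cite{PG,CWW25} indicates that some restriction is needed for waves of elevation. Our constant $\gamma_0$ comes from a compactness argument and is not explicit. We prove neither uniqueness at a given speed nor any dynamical stability. On the symmetry of interfacial solitary waves, see~\cite{CS}.
\end{Remark}

\subsection{Outline of the paper}
Section~\ref{S.structure} collects elementary properties of~\eqref{fE}. The tools used there, namely the Dubreil-Jacotin transformation and the flow force, are classical~\cite{Benjamin,AT86}.

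Theorem~\ref{T.slope} is proved in Section~\ref{S.slope}, which contains the main new idea. We divide the stream function by an affine weight in {\em one} of the two layers. This makes Bernoulli's condition monotone in the vertical variable, so that the method of moving planes~\cite{Serrin} applies vertically. A maximum principle for a weighted slope then gives the constant $\sqrt3$. For slope bounds in the case of a single fluid, see~\cite{Amick87,SW}.

In Section~\ref{S.exist} we turn the slope bound into uniform estimates, and obtain solitary waves as long-wave limits of periodic ones, an approach that goes back to~\cite{AmickToland,Turner}. We keep the speed fixed and bifurcate in the period, which is why every speed is reached. Section~\ref{S.ends} treats the two ends of the range of speeds, and Section~\ref{S.deep} the limiting case $\delta=0$. Appendix~\ref{S.tools} states the standard results that we use, and Appendix~\ref{S.holder} proves a H\"older estimate for the velocity.

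\section{Variational structure, laminar flows and flow force}\label{S.structure}
\subsection{Normalization and variational structure}
For waves of depression, set $(\rho,D)=(\gamma,\delta^{-1})$ and replace $\Psi$ by $-\Psi(x,-z)$. For waves of elevation, set $(\rho,D)=(\gamma^{-1},\delta)$ and replace $\Psi$ by $\delta\Psi(x/\delta,z/\delta)$. In both cases the channel becomes $-1<z<D$, and $\Gamma\subset\{z\ge0\}$. Let $\Omega_+$ and $\Omega_-$ be the regions above and below $\Gamma$. Put $a=\sqrt\rho$, and define $u=\Psi$ in $\Omega_+$ and $u=a\Psi$ in $\Omega_-$. With $q=|\nabla u|$, and $q_\pm$ its two traces on $\Gamma$, system~\eqref{fE} reads
\begin{equation}\label{P}
\left\{\begin{array}{l}
\Delta u=0\text{ in }\Omega_\pm,\qquad u|_{z=-1}=-a,\quad u|_\Gamma=0,\quad u|_{z=D}=D,\\[1ex]
q_+^2-q_-^2=Q(z)\eqdef1-\rho+2\lambda z\quad\text{on }\Gamma,
\end{array}\right.
\end{equation}
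where $\lambda\eqdef(\rho+D^{-1})/c^2$. The inequalities between $\delta$ and $\sqrt\gamma$ in Theorems~\ref{T.exist} and~\ref{T.elev} both become $\rho D^2>1$. The range $1<c<c_{\max}$ becomes
\[
\lambda_*<\lambda<\lambda_0,\qquad \lambda_*\eqdef\frac{(1+a)^2}{1+D},\quad\lambda_0\eqdef\rho+\frac1D .
\]
By the maximum principle and Hopf's lemma, $\pm u>0$ in $\Omega_\pm$ and $q_\pm>0$. Until Section~\ref{S.deep}, $D$ is finite.

We call a solution of~\eqref{P} {\em regular} if $u$ is smooth with bounded derivatives on each $\overline{\Omega_\pm}$ and $\inf u_z>0$. No behavior at infinity is prescribed. Then $\Gamma$ is a graph $z=\eta(x)$, and we define the height function $Z$ on $\RR\times[-a,D]$ by $u(x,Z(x,s))=s$. Let
\[\Phi(p)\eqdef\frac{1+p_1^2}{2p_2}\qquad(p_2>0),\]
whose Hessian $\Phi''$ is positive definite. Since $\Phi'(\nabla Z)=-(u_x,q^2/2)$, system~\eqref{P} is equivalent to
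\begin{equation}\label{H}
\dv\Phi'(\nabla Z)+\tfrac12Q(Z)\,\md=0,\qquad Z(x,-a)=-1,\quad Z(x,D)=D,
\end{equation}
where $\md$ is the length measure on $\{s=0\}$. Consequently $w=Z_x$ solves
\begin{equation}\label{lin}
\dv(A\nabla w)+\lambda w\,\md=0,\qquad A=\Phi''(\nabla Z).
\end{equation}
The difference of two solutions solves the same equation, with $A$ replaced by an average of $\Phi''$. A nonnegative solution or supersolution of~\eqref{lin} satisfies $\dv(A\nabla w)\le0$, so it is either positive in the interior or identically zero.

A monotone solitary wave is regular. Indeed, $u_z$ has a positive lower bound on both sides of $\Gamma$, and it extends evenly across the walls as a harmonic function. Moreover $u_x\ge0$ for $x>0$ by the maximum principle in each layer, so that $Z_x<0$ in $(0,\infty)\times(-a,D)$.

\subsection{Laminar flows}
For $-1<t<D$, let $U^t(z)$ be the piecewise affine function with values $-a,0,D$ at $z=-1,t,D$. Its height function is $Z^t(s)=Z^0(s)+te(s)$, where $e$ is piecewise affine with values $0,1,0$ at $s=-a,0,D$. Define
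\[
W(t)\eqdef t^2\Big(\frac\rho{1+t}+\frac1{D-t}-\lambda\Big),\quad\text{so that}\quad W'(t)=\frac{D^2}{(D-t)^2}-\frac\rho{(1+t)^2}-Q(t).
\]
The $x$-independent solutions, or {\em laminar flows}, are the $U^t$ with $W'(t)=0$.

Assume $\rho D^2>1$. The strictly convex function $\frac\rho{1+t}+\frac1{D-t}$ equals $\lambda_0$ at $t=0$. It attains its minimum $\lambda_*$ at $t_*=(aD-1)/(1+a)>0$, which is the level corresponding to $\zeta_*$. Let $\lambda_*<\lambda<\lambda_0$. Then $W''(0)=2(\lambda_0-\lambda)>0$, $W(t_*)<0$, $W\to\infty$ at $t=D$, and $W''$ is strictly convex. Hence $W'$ has exactly three zeros $0<t_1<t_2$, all simple, and
\begin{equation}\label{W}
W>0\text{ on }(0,t_1],\qquad W''(t_1)<0,\qquad W(t_2)<0,\qquad \frac{D^2}{(D-t_2)^2}\le1+2\lambda D .
\end{equation}
On $[0,D)$, the derivative $W'$ is negative exactly on $(t_1,t_2)$.

\begin{Lemma}\label{L.compare}
Let $u$ be a regular solution. If $\eta\le t$ then $u\ge U^t$, and if $\eta\ge t$ then $u\le U^t$. If $\eta$ is not constant and attains a maximum $t$, then $W'(t)<0$. If it is not constant and attains a minimum $t$, then $W'(t)>0$.
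\end{Lemma}
\begin{proof}
Let $\eta\le t$. The maximum principle gives $u\ge U^t$ in $\Omega_-$ and in $\{z>t\}$, and $u\ge0\ge U^t$ in between. At a point where $\eta=t$ we deduce $q_-\le a/(1+t)$. If $\eta\not\equiv t$, Hopf's lemma in $\{z>t\}$ gives $q_+>D/(D-t)$ there. Bernoulli's condition then yields $W'(t)<0$. The other case is symmetric.
\end{proof}

\subsection{Flow force}
\begin{Lemma}\label{L.force}
For a regular solution, the quantity
\[
S\eqdef W(\eta(x))+\int_{-1}^D\big(u_z-\partial_zU^{\eta(x)}\big)^2\,\dd z-\int_{-1}^Du_x^2\,\dd z
\]
is independent of $x$. If the solution is even about $x=x_0$, then $S\ge W(\eta(x_0))$, with equality only for a laminar flow.
\end{Lemma}
\begin{proof}
Up to an additive constant, $S=\int_{-1}^D(u_z^2-u_x^2)\,\dd z+\int_\eta^DQ\,\dd z$. In each layer $\partial_x(u_z^2-u_x^2)=2\partial_z(u_xu_z)$, and $u_x=-\eta'u_z$ on $\Gamma$. Hence $S'=\eta'(q_+^2-q_-^2-Q(\eta))=0$. On an axis of symmetry $u_x=0$, which gives the inequality. In the case of equality, $u$ has the Cauchy data of $U^{\eta(x_0)}$ on that axis, so the two functions coincide.
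\end{proof}

A solitary wave has $S=0$. Thus every monotone solitary wave satisfies
\begin{equation}\label{amp}
\frac\rho{1+\eta(0)}+\frac1{D-\eta(0)}<\lambda .
\end{equation}
This gives the classical bound $c<c_{\max}$. It also shows that the wave is slower than the solution of~\eqref{GN} with the same amplitude, whenever there is one.

\subsection{Second variation}
At a laminar flow $Z^t$ one has $A={\rm diag}(q,q^3)$, and the solutions of $\dv(A\nabla w)=0$ in each layer are harmonic in the variables $(x,Z^t(s))$. Consider the solution $w=\sin(kx)f_k(s)$ with $f_k(0)=1$ which vanishes on the walls. It satisfies $\dv(A\nabla w)+\Lambda_t(k)w\,\md=0$, where
\[
\Lambda_t(k)\eqdef q_+^2\,k\coth(k(D-t))+q_-^2\,k\coth(k(1+t)).
\]
The function $\Lambda_t$ increases strictly from $\Lambda_t(0^+)=\lambda+\frac12W''(t)$ to $+\infty$.

We say that a regular solution is {\em stable} on an interval $I$ if
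\begin{equation}\label{stable}
\iint A\nabla\varphi\cdot\nabla\varphi\ \ge\ \lambda\int\varphi(x,0)^2\,\dd x\qquad\text{for all }\varphi\in C_c^\infty(I\times(-a,D)).
\end{equation}
This is a variational notion, unrelated to the time evolution. It is preserved under local limits.

\begin{Lemma}\label{L.stable}
If $Z_x<0$ in $I\times(-a,D)$, then $Z$ is stable on $I$. If a laminar flow $Z^t$ is stable on $\RR$, then $W''(t)\ge0$.
\end{Lemma}
\begin{proof}
For the first claim, test~\eqref{lin} with $\varphi^2/w$, where $w=-Z_x$, and use $A\nabla w\cdot\nabla(\varphi^2/w)\le A\nabla\varphi\cdot\nabla\varphi$. For the second, by density we may take $\varphi=\sin(kx)f_k(s)$ on $0<x<\pi/k$. This gives $\Lambda_t(k)\ge\lambda$, and we let $k\to0$.
\end{proof}

\section{Absence of overturning}\label{S.slope}
In this section we assume that there is $\ell\in\RR$ such that
\begin{equation}\label{hyp}
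\ell<\inf_\Gamma z\qquad\text{and}\qquad Q(\ell)+\inf_\Gamma q_-^2>0 .
\end{equation}
We put $y=z-\ell$ and write Bernoulli's condition as
\begin{equation}\label{key}
\frac{q_+^2}{y^2}=\frac{q_-^2+Q(\ell)}{y^2}+\frac{2\lambda}y\qquad\text{on }\Gamma.
\end{equation}
The right-hand side is increasing in $q_-$ and strictly decreasing in $y$.

For a solitary wave of depression we have $Q(0)=1-\gamma\ge0$, $\Gamma\subset\{z\ge0\}$ and $\inf q_->0$. Thus~\eqref{hyp} holds for small $\ell<0$, and Theorem~\ref{T.slope} follows from the next two propositions.

\subsection{The interface is a graph}
\begin{Proposition}\label{P.graph}
A solitary wave with $\Gamma\subset\{z\ge0\}$ which satisfies~\eqref{hyp} is regular.
\end{Proposition}
\begin{proof}
Define the Lipschitz function
\[v\eqdef u/y\ \text{ in }\overline{\Omega_+},\qquad v\eqdef u\ \text{ in }\overline{\Omega_-}.\]
Then $\mathcal Lv\eqdef\Delta v+2v_z/y=0$ in $\Omega_+$, and $\Delta v=0$ in $\Omega_-$. On $\Gamma$, an inequality for $v_z$ refers to both traces $v^\pm_z$.

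In $\Omega_+$ we have $y^2v_z=yu_z-u\to-\ell>0$ as $|x|\to\infty$. Hence there is $R$ such that $v_z>0$ for $|x|\ge R$, in both layers. The maximum principle gives $u\le z$ in $\Omega_+$. Since $z/(z-\ell)$ is increasing, it follows that $v_z>0$ on $z=D$, and that
\begin{equation}\label{walls}
v(x,-1)<v(x,z)<v(x,D)\qquad(-1<z<D).
\end{equation}

For $-1<m<D$, let $X^*=(x,2m-z)$ be the reflection of $X=(x,z)$, and set
\[w_m(X)\eqdef v(X^*)-v(X)\quad\text{on}\quad\Sigma_m\eqdef\{\max(-1,2m-D)\le z<m\}.\]
Then $w_m>0$ for $|x|\ge R$ and, by~\eqref{walls}, on the lower edge of $\Sigma_m$. Call $m$ {\em good} if $w_m>0$ in $\Sigma_m$ and $v_z>0$ on $\{z=m\}$. By compactness of $\{|x|\le R\}$, this is an open condition, and it holds for $m$ near $D$. Suppose that all values in $(m,D)$ are good, so that $w_m\ge0$ in $\Sigma_m$ and $v_z\ge0$ in $\{z\ge m\}$. We show that $m$ is good.

\smallskip\noindent{\em No zero of $w_m$ lies on $\Gamma$.} If $X\in\Sigma_m\cap\Gamma$ were a zero, then $X^*\in\Gamma$. Since $w_m\ge0$ near $X$, the curve $\Gamma$ and its reflection have the same oriented normal at $X$. Differentiating along this normal on each side gives
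\[\frac{q_+(X^*)}{y(X^*)}\ge\frac{q_+(X)}{y(X)},\qquad q_-(X^*)\le q_-(X).\]
As $y(X^*)>y(X)$, this contradicts~\eqref{key}.

\smallskip\noindent{\em No zero of $w_m$ lies elsewhere.} Where $v(X)$ and $v(X^*)$ are both negative, $w_m$ is harmonic. Where both are positive,
\[\mathcal Lw_m(X)=-2v_z(X^*)\Big(\frac1{y(X)}+\frac1{y(X^*)}\Big)\le0 .\]
By the strong maximum principle and the previous step, the zero set of $w_m$ is open in $\Sigma_m$. It is also closed and is not the whole of $\Sigma_m$, so it is empty.

\smallskip\noindent{\em The derivative $v_z$ is positive on $\{z=m\}$.} Away from $\Gamma$, this is Hopf's lemma for $w_m$. Suppose that it fails at $X\in\Gamma$. Then $\Gamma$ is vertical at $X$, say with $\Omega_+$ on its right. Thus $v^\pm_z(X)=0$ and $v_x^\pm(X)>0$. Since $v_z\ge0$ along $\{z=m\}$, we have $v^+_{xz}(X)\ge0\ge v^-_{xz}(X)$. Therefore the upward derivative along $\Gamma$ at $X$ of $q_+^2/y^2=|\nabla v^+|^2$ is nonnegative, and that of $q_-^2$ is nonpositive. This again contradicts~\eqref{key}.

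\smallskip
So every $m$ is good, and $u_z>0$ in the open channel. On the walls $u_z>0$ by Hopf's lemma. The behavior at infinity then gives $\inf u_z>0$.
\end{proof}

\subsection{The bound on the slope}
\begin{Proposition}\label{P.slope}
A regular solution which satisfies~\eqref{hyp} has $\sup|\eta'|<\sqrt3$.
\end{Proposition}
\begin{proof}
Write $u_z+iu_x=qe^{i\theta}$ with $|\theta|<\pi/2$, and set $\sigma=u_x/u_z=\tan\theta$. In each layer, $\log q+i\theta$ is a holomorphic function of $x+iz$. Both traces of $\sigma$ on $\Gamma$ equal $-\eta'$, and $\sigma=0$ on the walls.

In $\Omega_+$, the function $Y=yu_z-u$ satisfies $\Delta Y-2Y_z/y=0$. It has a positive lower bound on $\Gamma$. On $z=D$, Lemma~\ref{L.compare} with $t=\inf\eta$ gives $u_z\ge D/(D-t)$, so that $Y\ge D(t-\ell)/(D-t)>0$. Hence $\inf_{\Omega_+}Y>0$. It follows that
\[\tau\eqdef\frac{u}{yu_z}\]
takes its values in a compact subset of $[0,1)$, and we may define
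\[K\eqdef\sup_{\Omega_+}\frac{\sigma^2}{1-\tau}\ \ge\ \sup|\eta'|^2,\qquad G\eqdef\sigma^2+K\tau\le K .\]
We may assume $K>0$. Replacing the solution by a limit of horizontal translates, which preserves~\eqref{hyp}, we may also assume that $G=K$ at some $X\in\overline{\Omega_+}$. Then $\sigma(X)\ne0$, so $X$ is not on the wall. By reflection in $x$ we take $\sigma(X)>0$.

\smallskip\noindent{\em The point $X$ is not on $\Gamma$.} Suppose that it is, so that $\sigma(X)^2=K$. Let $\nu=(\sin\theta,\cos\theta)$ be the normal pointing into $\Omega_+$, and $T=(-\cos\theta,\sin\theta)$ the tangent. The Cauchy-Riemann equations give $\partial_T\log q=-\partial_\nu\theta$ on each side. By the maximum principle, $\theta$ attains its maximum over $\overline{\Omega_-}$ at $X$. Therefore $\partial_Tq_-^2\le0$ at $X$, and Bernoulli's condition gives $\partial_Tq_+^2\le2\lambda\sin\theta$. By~\eqref{key} we have $q_+^2>2\lambda y$. Hence, on the upper side,
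\[-\partial_\nu\theta=\frac{\partial_Tq_+^2}{2q_+^2}<\frac{\sin\theta}{2y}.\]
Since $\partial_\nu\tau=1/(y\cos\theta)$ on $\Gamma$, we obtain
\[
\partial_\nu G=\frac{2\sigma}{\cos^2\theta}\,\partial_\nu\theta+\frac K{y\cos\theta}>\frac{K-\sigma^2}{y\cos\theta}=0 .
\]
This is impossible at a maximum of $G$.

\smallskip\noindent{\em An interior maximum forces $K\le3$.} The functions $\sigma$ and $\tau$ are unchanged by dilations of $(x,y)$, so for this local computation we may take $y(X)=1$. Let $b=\nabla u_z/u_z$ and $b^\perp=(-b_2,b_1)=\nabla u_x/u_z$. We differentiate $\sigma u_z=u_x$ and $\tau yu_z=u$, and use that $u$ is harmonic. At $X$ this gives
\begin{align*}
\nabla\sigma&=b^\perp-\sigma b,&\Delta\sigma&=2\sigma|b|^2,\\
\nabla\tau&=(\sigma,1-\tau)-\tau b,&\Delta\tau&=-2(1-\tau)-2\,b\cdot\nabla\tau .
\end{align*}
Put $r=1-\tau(X)>0$, so that $\sigma^2=Kr$. The condition $\nabla G=0$ reads $K\nabla\tau=-2\sigma\nabla\sigma$. It gives $K\,b\cdot\nabla\tau=2\sigma^2|b|^2$, and also
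\[K(\sigma,r)=K(1+r)\,b-2\sigma b^\perp,\qquad\text{whence}\qquad|b|^2=\frac{Kr(K+r)}{K(1+r)^2+4r}.\]
Therefore
\[
0\ge\Delta G=2(1+\sigma^2)|b|^2-2Kr=\frac{2Kr^2(K+1)(K-3)}{K(1+r)^2+4r},
\]
and $K\le3$.

\smallskip
Finally, if $\sup|\eta'|^2=3$, then $K=3$ and the translates above can be chosen so that $X\in\Gamma$. This has been excluded.
\end{proof}

\begin{Remark}[The constant]
For the corner flow $u={\rm Im}\,(x+iy)^{3/2}$ in the sector $0<\arg(x+iy)<2\pi/3$, the quotient $\sigma^2/(1-\tau)$ is identically $3$. This is von K\'arm\'an's flow at the nose of a gravity current~\cite{Karman,CWW25}, whose interface is inclined at $60^\circ$. It is what suggests the choice of this quotient.
\end{Remark}

\section{Existence}\label{S.exist}
\subsection{A priori estimates}
For $M\ge1$, consider regular solutions such that
\begin{equation}\label{class}
M^{-1}\le\rho\le2,\qquad M^{-1}\le\lambda\le M,\qquad 0\le\eta\le\min(M,D-M^{-1}),\qquad|\eta'|\le\sqrt3 .
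\end{equation}
No upper bound on $D$ is imposed. The following lemma is proved in Appendix~\ref{S.holder}.

\begin{Lemma}\label{L.holder}
Under~\eqref{class}, $\Vert\nabla u\Vert_{C^{0,\alpha}(\overline{\Omega_\pm})}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $M$.
\end{Lemma}

\begin{Proposition}\label{P.compact}
There is $\kappa=\kappa(M)\in(0,1]$ with the following property. Every regular solution satisfying~\eqref{class} and $\rho\le1+\kappa$ has $u_z^2\ge2\kappa$ and $\sup|\eta'|<\sqrt3$. Moreover, for each $j\ge1$, the derivatives of order $j$ of $u$ and $Z$ in each layer are bounded in terms of $M$ and $j$.
\end{Proposition}
\begin{proof}
We first bound $q_\pm$ from below. Suppose that there are solutions $u_n$ with $\rho_n\le1+1/n$ and $\min(q_+,q_-)\to0$ at $(0,\eta_n(0))$. By Lemma~\ref{L.holder}, along a subsequence $\rho_n$ and $\lambda_n$ converge, and $\eta_n$, $u_n$ and the gradients on both sides of the interface converge locally uniformly. In the limit $\rho\le1$, $\eta\ge0$ is Lipschitz, and $u$ is harmonic and $C^{1,\alpha}$ on each side of $\Gamma$. Also $u<0$ in $\Omega_-$, and $q_+^2-q_-^2=Q(\eta)\ge0$ on $\Gamma$. Thus $q_-=0$ at $X=(0,\eta(0))$.

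Suppose first that $Q(\eta(0))>0$. Then $q_+(X)>0$. Since $u_z\ge q/2$ on the interfaces, the functions $\eta_n'=-\partial_xu_n/\partial_zu_n$, computed from above, are bounded in $C^{0,\alpha}$ near $0$. So $\Gamma$ is $C^{1,\alpha}$ near $X$, and Hopf's lemma gives $q_-(X)>0$, a contradiction.

Suppose next that $Q(\eta(0))=0$. Then $\rho=1$ and $\eta(0)=0$. The function $u$ is subharmonic near $X$, because $q_+\ge q_-$ on $\Gamma$. By Lemma~\ref{L.compare}, $u\le U^0=z$, with equality at $X$. Hence $u=z$ near $X$ and $q_-(X)=1$, again a contradiction.

Thus, for $\kappa$ small enough, $u_z^2\ge2\kappa$ on both sides of $\Gamma$. The maximum principle extends this bound to both layers, after even reflection of $u_z$ across the walls. Equation~\eqref{H} is now uniformly elliptic, and Schauder estimates give the higher derivatives. Finally $Q(0)+\inf q_-^2\ge\kappa$, so that~\eqref{hyp} holds for small $\ell<0$ and Proposition~\ref{P.slope} applies.
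\end{proof}

We call a pair $(\rho,D)$ {\em admissible} if $\rho D^2>1$ and, for some $M$,
\[
M^{-1}\le\rho\le1+\kappa(M),\quad[\lambda_*,\lambda_0]\subset[M^{-1},M],\quad t_2\le\min(M,D-M^{-1})\ \text{ for all }\lambda\in(\lambda_*,\lambda_0).
\]
By~\eqref{W}, every pair with $\rho D^2>1$ and $\rho\le1$ is admissible. Also, a single $M$ meets the conditions on $\lambda$ and $t_2$ for all pairs with $\rho D^2>1$, $1\le\rho\le2$ and $D\le\bar\delta$. With this $M$ we set $\gamma_0=1/(1+\kappa(M))$. The parameters in Theorems~\ref{T.exist}, \ref{T.ends} and~\ref{T.elev} are then all admissible.

For the rest of this section we fix an admissible pair and $\lambda\in(\lambda_*,\lambda_0)$.

\subsection{Periodic waves}
\begin{Proposition}\label{P.periodic}
For arbitrarily large $L$ there is an even, $2L$-periodic regular solution such that $Z_x<0$ in $(0,L)\times(-a,D)$, $|\eta'|<\sqrt3$, and
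\[0<\eta(L)<t_1<\eta(0)<t_2 .\]
\end{Proposition}
\begin{proof}
{\em Bifurcation.} We look for $Z(x,s)=Z^{t_1}(s)+\phi(kx,s)$, with $k=\pi/L$. Here $\phi$ belongs to the space of continuous functions which are even and $2\pi$-periodic in the first variable, are $C^{2,1/2}$ on each closed layer, and vanish on the walls. Let $F(k,\phi)$ be the left-hand side of~\eqref{H}, viewed as a pair: an even periodic $C^{0,1/2}$ function in each layer, and an even periodic $C^{1,1/2}$ density on $\{s=0\}$. The map $F$ is smooth on the convex open set $V=\{k>0,\ \inf Z_s>0\}$. It satisfies $F(k,0)=0$, and its zeros are regular solutions.

The derivative $D_\phi F$ is the operator in~\eqref{lin}. Its principal part is an isomorphism by the Lax-Milgram theorem and Schauder estimates, and the remaining term is compact. So it is Fredholm of index zero throughout $V$.

By~\eqref{W}, $\Lambda_{t_1}(0^+)<\lambda$. Hence $\Lambda_{t_1}(k_1)=\lambda$ for exactly one $k_1>0$. By Fourier series, the kernel of $D_\phi F(k_1,0)$ is spanned by $\phi_1(\xi,s)=\cos(\xi)f_{k_1}(s)$. The operator is symmetric, so its range is orthogonal to $\phi_1$. The pairing of $D_kD_\phi F(k_1,0)\phi_1$ with $\phi_1$ equals $-2k_1\iint q\,(\partial_\xi\phi_1)^2\ne0$. Thus Theorem~\ref{T.bif} applies, and yields a connected set $\CC\subset V$ of solutions containing $(k_1,0)$.

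\smallskip\noindent{\em Properties preserved along $\CC$.} For $(k,\phi)\in V$, let $\mu_1\le\mu_2\le\dots$ be the min-max values of the quotient
\[\iint A\nabla\varphi\cdot\nabla\varphi\ \Big/\int\varphi(x,0)^2\,\dd x\qquad\text{on }H^1_0\big((0,L)\times(-a,D)\big).\]
Since the trace is compact, these are the eigenvalues of $\dv(A\nabla\varphi)+\mu\varphi\,\md=0$. They depend continuously on $(k,\phi)$. If $\varphi$ is a minimizer, so is $|\varphi|$, which is then positive by the strong maximum principle. Hence $\mu_1<\mu_2$, and the first eigenfunction has a strict sign. At $(k,0)$ we have $\mu_1=\Lambda_{t_1}(k)$. At a non-laminar solution, $\lambda$ is an eigenvalue, with eigenfunction $Z_x$.

Let $\CC'$ be the subset of $\CC$ on which
\[0<\eta<t_2,\qquad\max|\eta'|<\sqrt3,\qquad\mu_1=\lambda .\]
It contains $(k_1,0)$. We show that it is open and closed in $\CC$.

Near a point of $\CC'$, the first two conditions persist and $\mu_2>\lambda$. The only laminar flow with $0<\eta<t_2$ is $Z^{t_1}$. So every nearby solution with $\phi\ne0$ is non-laminar, and has $\mu_1=\lambda$. The same equality holds for limits of such solutions. Thus $\CC'$ is open.

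By Lemma~\ref{L.compare}, $\min\eta\le t_1\le\max\eta$ on $\CC'$. A limit point therefore satisfies $0\le\min\eta\le t_1\le\max\eta\le t_2$. It is either $Z^{t_1}$ or non-laminar, and Lemma~\ref{L.compare} gives $0<\eta<t_2$. It satisfies~\eqref{class}, so $\max|\eta'|<\sqrt3$ by Proposition~\ref{P.compact}. Finally $\mu_1=\lambda$ by continuity. Thus $\CC'$ is closed, and $\CC'=\CC$.

\smallskip\noindent{\em Conclusion.} If $(k,0)\in\CC$, then $\Lambda_{t_1}(k)=\lambda$, so $k=k_1$. By Theorem~\ref{T.bif}, $\CC$ is not compact. By Proposition~\ref{P.compact}, the matrices $A$ are uniformly elliptic on $\CC$. Since
\[\int\varphi(x,0)^2\,\dd x\le2\Vert\varphi\Vert_{L^2}\Vert\varphi_s\Vert_{L^2}\le k^{-1}\Vert\nabla\varphi\Vert_{L^2}^2,\]
the identity $\mu_1=\lambda$ bounds $k$ from above. If $k$ were also bounded away from zero, Proposition~\ref{P.compact} would make $\CC$ a compact subset of $V$. So $\CC$ contains non-laminar solutions with arbitrarily large $L$. For these, $Z_x$ is a first eigenfunction. It is negative on $(0,L)\times(-a,D)$, after a translation by $L$ if necessary. Lemma~\ref{L.compare} gives $\eta(L)<t_1<\eta(0)$.
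\end{proof}

\subsection{Solitary waves}
\begin{Proposition}\label{P.solitary}
There is a monotone solitary wave with $0<\eta<t_2$ and $\sup|\eta'|<\sqrt3$.
\end{Proposition}
\begin{proof}
Take the periodic waves of Proposition~\ref{P.periodic} with $L_n\to\infty$. By Proposition~\ref{P.compact}, a subsequence converges locally smoothly to a regular solution $Z$ satisfying~\eqref{class}. This solution is even, and $\eta(0)\ge t_1$. It is nonincreasing on $(0,\infty)$, and it is stable there by Lemma~\ref{L.stable}. Lemma~\ref{L.force} at $x_0=L_n$ and~\eqref{W} give $S_n\ge W(\eta_n(L_n))>0$. So the flow force of $Z$ satisfies $S\ge0$.

As $x\to\infty$, $Z$ converges with all its derivatives to a laminar flow $Z^t$, where $t\in\{0,t_1,t_2\}$. Since $W(t)=S\ge0$, we have $t\ne t_2$. Since $Z^t$ is stable on $\RR$, we have $W''(t)\ge0$, so $t\ne t_1$. Hence $t=0$, and $Z$ is a monotone solitary wave. The strict inequalities follow from Lemma~\ref{L.compare} and Proposition~\ref{P.compact}.
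\end{proof}

This proves the existence statements of Theorems~\ref{T.exist} and~\ref{T.elev}.

\section{The two ends of the range of speeds}\label{S.ends}
\subsection{Necessity of the range}
Let $\rho D^2>1$, and consider a monotone solitary wave with $\eta\ge0$. Then $\lambda>\lambda_*$ by~\eqref{amp}. By Lemma~\ref{L.stable} its limit $Z^0$ is stable, so $\lambda\le\lambda_0$. The next lemma excludes the endpoint, and completes the proof of the equivalences in Theorems~\ref{T.exist} and~\ref{T.elev}.

\begin{Lemma}\label{L.critical}
Let $\rho D^2>1$ and $\lambda=\lambda_0$. A regular solution with $\eta\ge0$ and $\eta(+\infty)=0$ has $\eta\equiv0$.
\end{Lemma}
\begin{proof}
Suppose that $\eta\not\equiv0$. By Lemma~\ref{L.compare}, $Z\ge Z^0$. By the strong maximum principle and Hopf's lemma on the walls, $Z(0,\cdot)\ge Z^0+2\varepsilon e$ for some small $\varepsilon>0$. Here $W'(0)=W''(0)=0$ and $W'''(0)=6(D^{-2}-\rho)<0$, so we may also assume that $W'\le0$ on $[-\varepsilon,\varepsilon]$.

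For $t_0\in[-\varepsilon/2,\varepsilon]$ and positive constants $N_1,N_2,\beta$, define
\[
t(x)=t_0-N_2^{-1}\log(1+N_2\beta x),\qquad\underline Z=Z^{t(x)}+N_1t'(x)^2(e-e^3).
\]
We use these on the bounded rectangle where $x\ge0$ and $t(x)\ge-\varepsilon$. Note that $|t'|\le\beta$ and $t''=N_2t'^2$. Below, $\beta$ is small depending on $N_1,N_2$, and the constants $c_1,C_1>0$ are independent of all three. In each layer,
\[
\underline Z_s^3\dv\Phi'(\nabla\underline Z)=\underline Z_s^2\underline Z_{xx}-2\underline Z_x\underline Z_s\underline Z_{xs}+(1+\underline Z_x^2)\underline Z_{ss}\ge\big(c_1N_2-C_1(1+N_1)\big)t'^2e .
\]
On $\{s=0\}$ we have $\underline Z=t$ and $\underline Z_s=Z^t_s-2N_1t'^2e'$, where $e'<0$ above and $e'>0$ below. With $q^2=(1+\underline Z_x^2)/\underline Z_s^2$, this gives
\[q_+^2-q_-^2-Q(t)\le W'(t)+(C_1-c_1N_1)t'^2 .\]
We choose $N_1$ large, then $N_2$ large. For all small $\beta$, the function $\underline Z$ is then a subsolution of~\eqref{H}, and $Z-\underline Z$ is a supersolution of an equation of the form~\eqref{lin}.

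The quotient $(Z-\underline Z)/e$ is continuous on the closed rectangle. It is positive on the two vertical sides, and it is positive everywhere when $t_0=-\varepsilon/2$. Its minimum depends continuously on $t_0$. This minimum cannot equal zero, by the strong maximum principle and Hopf's lemma. Hence $Z\ge\underline Z$ for $t_0=\varepsilon$. Letting $\beta\to0$ gives $\eta\ge\varepsilon$ on $(0,\infty)$, a contradiction.
\end{proof}

\subsection{Broadening}
We now prove Theorem~\ref{T.ends} and the last statement of Theorem~\ref{T.elev}. The waves under consideration have $|\eta_n'|<\sqrt3$, by Theorem~\ref{T.slope} or by assumption. They have $\lambda_*<\lambda_n<\lambda_0$ and, by Lemma~\ref{L.compare}, $0<\eta_n<t_2$. So Proposition~\ref{P.compact} applies uniformly. Every sequence of translates therefore has a subsequence converging to a regular solution with flow force zero. If this solution is monotone on a half-line, its limit at infinity is a laminar flow with
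\begin{equation}\label{double}
W(t)=W'(t)=0 .
\end{equation}

Let $\lambda_n\to\lambda_0$. Then~\eqref{double} forces $t=0$. By Lemma~\ref{L.critical}, every local limit of $\eta_n$ vanishes. Thus $\max\eta_n=\eta_n(0)\to0$.

Let $\lambda_n\to\lambda_*$. By~\eqref{amp}, $\eta_n(0)\to t_*$. Every local limit of the waves is even and has $S=0=W(t_*)$, so it is laminar by Lemma~\ref{L.force}. Thus $\eta_n\to t_*$ locally uniformly, and the points $x_n>0$ where $\eta_n(x_n)=t_*/2$ tend to infinity. A subsequence of $\eta_n(\cdot+x_n)$ converges to a nonincreasing function equal to $t_*/2$ at the origin. The only solutions of~\eqref{double} are now $0$ and $t_*$. So this function tends to $t_*$ at $-\infty$ and to $0$ at $+\infty$.\qed

\section{The case of infinite depth}\label{S.deep}
We prove Theorem~\ref{T.deep}. Fix $\rho=\gamma\le1$ and $\lambda=\rho/c^2$, with $c>1$. For all large $D$ we have $\rho D^2>1$ and $\lambda_*<\lambda<\lambda_0$, so Proposition~\ref{P.solitary} provides a solitary wave.

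We first bound its amplitude $h=\eta(0)$ independently of $D$. Take $X\in\Gamma$ at height $h/2$. The disk $B(X,h/2)$ lies in $\{0<z<h\}$. In this disk $\max(u,0)\le h$, and the Laplacian of $\max(u,0)$ is the measure with density $q_+$ on $\Gamma$. Inside $B(X,h/4)$, the curve $\Gamma$ has length at least $h/2$, and $q_+^2\ge2\lambda z\ge\lambda h/2$ on it. Let $\chi\ge0$ be a cut-off function supported in the larger disk, equal to $1$ on the smaller one, with $|\Delta\chi|\le Ch^{-2}$. Then
\[\frac h2\sqrt{\frac{\lambda h}2}\le\iint\max(u,0)\,\Delta\chi\le Ch .\]
Hence $h\le C/\lambda=Cc^2/\gamma$, with an absolute constant. On the other hand,~\eqref{amp} gives $h>c^2-1$.

Thus~\eqref{class} holds with $M$ independent of $D$. By Proposition~\ref{P.compact}, along a sequence $D\to\infty$ the waves converge locally smoothly to a solution in $\{z>-1\}$. The limit has bounded derivatives and $\inf u_z>0$. It is even, and it is nonincreasing and stable on $(0,\infty)$. It satisfies the claimed bounds on the slope and the amplitude. By Lemma~\ref{L.compare}, $z-M\le u\le z$ in $\Omega_+$.

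As $x\to\infty$, this solution converges to a laminar flow with interface at some level $t\ge0$. Since $u-z$ is bounded, that flow has $q_+=1$. Bernoulli's condition becomes $W'(t)=0$, where now $W(t)=t^2(\frac\rho{1+t}-\lambda)$. The proof of Lemma~\ref{L.stable} applies with $f_k(s)=e^{-ks}$ for $s>0$ and $\Lambda_t(k)=k+q_-^2k\coth(k(1+t))$, and gives $W''(t)\ge0$. But $W'$ is strictly concave and $W'(0)=0$, so $W''<0$ at any positive zero of $W'$. Hence $t=0$.

Finally, $u-z$ is bounded and harmonic in $\{z>M\}$, so its gradient tends to zero as $z\to\infty$, uniformly in $x$. The convergence $\nabla\Psi\to(0,1)$ as $|x|\to\infty$ is therefore uniform.\qed

\appendix
\section{Notations and standard tools}\label{S.tools}
The subscripts $x,z,s$ denote partial derivatives. Local smooth convergence of solutions means convergence of the height functions, with all derivatives, on compact subsets of each closed layer. We use the following known results.
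\begin{itemize}
\item The maximum principle holds for bounded solutions of $\Delta w+b\cdot\nabla w=0$, with $b$ bounded, in any open subset of a horizontal strip. A nonnegative weak solution of $\dv(A\nabla w)\le0$ in a domain, with $A$ bounded and uniformly elliptic, is positive or identically zero~\cite[Theorem 8.19]{GT}.
\item Hopf's lemma for harmonic functions holds in $C^{1,\alpha}$ domains; see~\cite{AN}.
\item Schauder estimates hold up to a flat interface, on each side, for divergence-form equations with piecewise H\"older coefficients and a prescribed jump of the conormal derivative~\cite[Chapter 3, \S16]{LU}. Applied to difference quotients of~\eqref{H} in $x$, they bound all derivatives of $Z$ in terms of $\inf Z_s$ and the piecewise $C^{0,\alpha}$ norm of $\nabla Z$.
\end{itemize}
We also use the following form of Rabinowitz's global bifurcation theorem.

\begin{Theorem}[{\cite[Theorem 4.3]{ShiWang}}]\label{T.bif}
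Let $X,Y$ be Banach spaces, $V\subset\RR\times X$ open and connected, and $F:V\to Y$ smooth with $F(k,0)=0$. Assume that $D_\phi F$ is Fredholm of index zero throughout $V$. Assume also that the kernel of $D_\phi F(k_1,0)$ is spanned by some $\phi_1\neq0$, and that $D_kD_\phi F(k_1,0)\phi_1$ is not in its range. Then $(k_1,0)$ lies in the closure in $V$ of $\{F=0,\ \phi\ne0\}$. Its connected component in this closure either is not compact or contains a point $(k,0)$ with $k\ne k_1$.
\end{Theorem}

\section{Proof of Lemma~\ref{L.holder}}\label{S.holder}
We apply Widman's hole-filling argument~\cite{Widman} to an equation for the angle of the velocity, of the kind used in~\cite{Farina}. No lower bound on $q$ is needed. All constants depend only on $M$.

For $x_0\in\RR$, let $B_r=\{(x-x_0)^2+(z-\eta(x))^2<r^2\}$. This is the image of a disk under a uniformly bi-Lipschitz map. With $r_0=1/(4M)$, the set $B_{4r_0}$ lies in the channel. Let $f=u_z+iu_x=qe^{i\theta}$. This function is holomorphic in each layer, and $|f'|=q|\nabla\theta|$.

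By Lemma~\ref{L.compare}, $z-M\le u\le z$ in $\Omega_+$, while $-a\le u\le0$ in $\Omega_-$. Interior estimates and reflection across the walls therefore bound $f$ and $f'$ where $|z-\eta(x)|\ge r_0/2$. Caccioppoli's inequality for the subharmonic functions $\max(\pm u,0)$ gives $\iint_{B_{2r_0}}q^2\le C$.

\smallskip\noindent{\em An energy inequality.} By Bernoulli's condition, the function $P=q^2-Q(z){\bf1}_{\Omega_+}$ is continuous across $\Gamma$. The Cauchy-Riemann equations give $(-P_z,P_x)=2q^2\nabla\theta+2\lambda({\bf1}_{\Omega_+},0)$. Hence, in the sense of distributions in the channel,
\[\dv(q^2\nabla\theta)=-\lambda\,\partial_x{\bf1}_{\Omega_+}.\]
The right-hand side is a measure whose mass in $B_{2r}$ is at most $Cr$. Recall that $\theta$ is continuous across $\Gamma$. We test the equation with $(\theta-\bar\theta)\chi^2$, where $|\bar\theta|\le\pi/2$ is a constant and $\chi$ is a cut-off function between $B_r$ and $B_{2r}$. For $r\le r_0$ we obtain
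\begin{equation}\label{cacc}
E(r)\eqdef\iint_{B_r\setminus\Gamma}|f'|^2\le\frac C{r^2}\iint_{B_{2r}\setminus B_r}q^2(\theta-\bar\theta)^2+Cr .
\end{equation}
In particular $E(r_0)\le C$.

\smallskip\noindent{\em A weighted Poincar\'e inequality.} Let $R_\pm=(B_{2r}\setminus B_r)\cap\Omega_\pm$. Let $m_\pm$ be the mean of $f$ over $R_\pm$, and $\theta_\pm=\arg m_\pm\in(-\frac\pi2,\frac\pi2)$. For complex numbers $\alpha_1,\alpha_2$ with positive real part,
\[\max(|\alpha_1|,|\alpha_2|)\,|\arg\alpha_1-\arg\alpha_2|\le\pi|\alpha_1-\alpha_2| .\]
Suppose that $|m_+|\ge|m_-|$, the other case being symmetric, and choose $\bar\theta=\theta_+$. Then
\[
q|\theta-\theta_+|\le\pi|f-m_+|\ \text{ in }R_+,\qquad q|\theta-\theta_+|\le2\pi|f-m_-|+|m_-|\,|\theta_+-\theta_-|\ \text{ in }R_- .
\]
On $\Gamma$, the two traces $f_\pm$ have the same argument $\theta$, so that
\[
|m_-|\,|\theta_+-\theta_-|\le|m_+|\,|\theta_+-\theta|+|m_-|\,|\theta-\theta_-|\le\pi|f_+-m_+|+\pi|f_--m_-| .
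\]
We square this inequality and average it over $\Gamma\cap(B_{2r}\setminus B_r)$. The sets $R_\pm$ are uniformly bi-Lipschitz images of half-annuli, so the Poincar\'e and trace inequalities hold on them with uniform constants. They give
\[\frac1{r^2}\iint_{B_{2r}\setminus B_r}q^2(\theta-\bar\theta)^2\le C\big(E(2r)-E(r)\big).\]

\smallskip\noindent{\em Conclusion.} Together with~\eqref{cacc}, this yields $E(r)\le\frac C{C+1}E(2r)+Cr$. By iteration, $E(r)\le Cr^{2\alpha}$ for $r\le r_0$, with some $\alpha\in(0,1)$, uniformly in $x_0$. Let $X=(x_0,z)$ with $r=|z-\eta(x_0)|\le r_0/2$. The Euclidean disk of center $X$ and radius $r/4$ lies in $B_{2r}\setminus\Gamma$, so the mean value property gives $|f'(X)|\le Cr^{\alpha-1}$. Integrating this bound along vertical segments and along vertical translates of $\Gamma$, we find that $f$ is bounded in $C^{0,\alpha}(\overline{\Omega_\pm})$.\qed

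\begin{thebibliography}{99}\small
\bibitem{Amick87} C.~J. Amick, Bounds for water waves, {\em Arch. Rational Mech. Anal.} 99 (1987).
\bibitem{Amick94} C.~J. Amick, On the theory of internal waves of permanent form in fluids of great depth, {\em Trans. Amer. Math. Soc.} 346 (1994).
\bibitem{AmickToland} C.~J. Amick and J.~F. Toland, On periodic water-waves and their convergence to solitary waves in the long-wave limit, {\em Philos. Trans. Roy. Soc. London A} 303 (1981).
\bibitem{AT86} C.~J. Amick and R.~E.~L. Turner, A global theory of internal solitary waves in two-fluid systems, {\em Trans. Amer. Math. Soc.} 298 (1986), 431--484.
\bibitem{AT89} C.~J. Amick and R.~E.~L. Turner, Small internal waves in two-fluid systems, {\em Arch. Rational Mech. Anal.} 108 (1989).
\bibitem{AN} D.~E. Apushkinskaya and A.~I. Nazarov, The normal derivative lemma and surrounding issues, {\em Russian Math. Surveys} 77 (2022).
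\bibitem{Benjamin} T.~B. Benjamin, A unified theory of conjugate flows, {\em Philos. Trans. Roy. Soc. London A} 269 (1971).
\bibitem{CCMRS} R.~Camassa, W.~Choi, H.~Michallet, P.-O. Rus\aa s and J.~K. Sveen, On the realm of validity of strongly nonlinear asymptotic approximations for internal waves, {\em J. Fluid Mech.} 549 (2006).
\bibitem{CWW20} R.~M. Chen, S.~Walsh and M.~H. Wheeler, Large-amplitude internal fronts in two-fluid systems, arXiv:2007.16055.
\bibitem{CWW25} R.~M. Chen, S.~Walsh and M.~H. Wheeler, Extreme internal waves: gravity currents and overturning fronts, arXiv:2511.05329.
\bibitem{CC} W.~Choi and R.~Camassa, Fully nonlinear internal waves in a two-fluid system, {\em J. Fluid Mech.} 396 (1999).
\bibitem{CS} W.~Craig and P.~Sternberg, Symmetry of free-surface flows, {\em Arch. Rational Mech. Anal.} 118 (1992).
\bibitem{DIT} V.~Duch\^ene, S.~Israwi and R.~Talhouk, A new class of two-layer Green-Naghdi systems with improved frequency dispersion, {\em Stud. Appl. Math.} 137 (2016); arXiv:1503.02397.
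\bibitem{DNW} V.~Duch\^ene, D.~Nilsson and E.~Wahl\'en, Solitary wave solutions to a class of modified Green-Naghdi systems, {\em J. Math. Fluid Mech.} 20 (2018); arXiv:1706.08853.
\bibitem{Farina} A.~Farina, One-dimensional symmetry for solutions of quasilinear equations in $\RR^2$, {\em Boll. Unione Mat. Ital.} 6-B (2003).
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, {\em Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{HM} K.~R. Helfrich and W.~K. Melville, Long nonlinear internal waves, {\em Annu. Rev. Fluid Mech.} 38 (2006).
\bibitem{Karman} T.~von K\'arm\'an, The engineer grapples with nonlinear problems, {\em Bull. Amer. Math. Soc.} 46 (1940).
\bibitem{LU} O.~A. Ladyzhenskaya and N.~N. Ural'tseva, {\em Linear and quasilinear elliptic equations}, Academic Press, 1968.
\bibitem{Mielke} A.~Mielke, Homoclinic and heteroclinic solutions in two-phase flow, in {\em Structure and dynamics of nonlinear waves in fluids}, World Scientific, 1995.
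\bibitem{Miyata} M.~Miyata, Long internal waves of large amplitude, in {\em Nonlinear water waves}, Springer, 1988.
\bibitem{PG} D.~I. Pullin and R.~H.~J. Grimshaw, Finite-amplitude solitary waves at the interface between two homogeneous fluids, {\em Phys. Fluids} 31 (1988).
\bibitem{Serrin} J.~Serrin, A symmetry problem in potential theory, {\em Arch. Rational Mech. Anal.} 43 (1971).
\bibitem{ShiWang} J.~Shi and X.~Wang, On global bifurcation for quasilinear elliptic systems on bounded domains, {\em J. Differential Equations} 246 (2009).
\bibitem{SW} W.~A. Strauss and M.~H. Wheeler, Bound on the slope of steady water waves with favorable vorticity, {\em Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{Sun} S.~M. Sun, Existence of solitary internal waves in a two-layer fluid of infinite depth, {\em Nonlinear Anal.} 30 (1997).
\bibitem{Turner} R.~E.~L. Turner, Internal waves in fluids with rapidly varying density, {\em Ann. Scuola Norm. Sup. Pisa} 8 (1981).
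\bibitem{TVB} R.~E.~L. Turner and J.-M. Vanden-Broeck, Broadening of interfacial solitary waves, {\em Phys. Fluids} 31 (1988).
\bibitem{Widman} K.-O. Widman, H\"older continuity of solutions of elliptic systems, {\em Manuscripta Math.} 5 (1971).
\end{thebibliography}
\end{document}
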